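# Moduli of local systems as strata of flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of framed local systems of rank $k$ on a surface of any genus, with enough marked points on its boundary, is an open Richardson variety of type $A$. The cluster structure of this stratum is that of Fock and Goncharov. We deduce that the cluster algebra attached to $SL_k$ and to any unpunctured surface with at least two marked points has, for suitable coefficients, a monoidal categorification.

## 1. Introduction

**1.1.** Let $G=GL_n(\mathbb C)$, and let $B$ and $B^-$ be the subgroups of upper and lower triangular matrices. For $v\le w$ in $S_n$ put
$$C_w=BwB/B,\qquad C^v=B^-vB/B,\qquad \mathcal R_{v,w}=C^v\cap C_w .$$
The open Richardson varieties $\mathcal R_{v,w}$ stratify $G/B$.

Using a category $\mathcal C_{v,w}$ of modules over a preprojective algebra, Leclerc [L] found a cluster algebra inside $\mathbb C[\mathcal R_{v,w}]$ and conjectured that it is the whole ring. (He works in $B^-\backslash G$. Transposition, which inverts $v$ and $w$, converts his conventions into ours.) In type $A$ the conjecture is now a theorem [SSB]. Cluster structures on the strata were also built in [I, GLSS, CGGLSS, BY], and their monoidal categorification is the subject of [Bi, KKOP].

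**1.2.** Leclerc's question was modelled on two families of examples: double Bruhat cells and decorated Teichmüller spaces. This paper is about the second family and its generalization to higher rank.

A *marked surface* is a compact connected oriented surface $\Sigma$ with nonempty boundary and finitely many marked points on the boundary. We require at least one marked point on each boundary component, and at least three on a disc. There are no punctures. To $\Sigma$ and $k\ge2$, Fock and Goncharov [FG] attach:

- a cluster variety $\mathcal A_k(\Sigma)$ of decorated $SL_k$-local systems;
- its exchange quiver $Q_k(\Sigma)$, defined up to mutation;
- a higher Teichmüller space $\mathcal T_k(\Sigma)$, the positive part of the space of framed $PGL_k$-local systems.

For a disc, $\mathcal A_k(\Sigma)$ is a double Bott–Samelson cell [SW], and so belongs to Lie theory. In positive genus, the closest result we know is Mellit's decomposition of character varieties into many pieces built from braid varieties [Me]. We shall see that a single stratum suffices.

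**1.3.** Suppose that the $i$th boundary component has $m_i\ge2$ marked points. Choose on it $\lfloor m_i/2\rfloor$ pairwise disjoint segments between consecutive marked points, and call them *pinned*. Let $M_k(\Sigma)$ be the moduli space of the following data:

- a local system of rank $k$ on $\Sigma$;
- a complete flag at each marked point, consecutive flags being transversal;
- a flat basis on each pinned segment, in which the initial flag is the standard flag $E$ of $\mathbb C^k$ and the final flag is the opposite flag $E^-$.

Our main result is the following.

**Theorem 1.1.** *For all $g\ge0$ and $b\ge1$ there is an integer $m_0$ with the following property. Let $\Sigma$ have genus $g$ and $b$ boundary components, each with at least $m_0$ marked points. Let $k\ge2$ and $n=k\sum_i\lfloor m_i/2\rfloor$. Then there are explicit permutations $v\le w$ in $S_n$ such that:*

1. *$M_k(\Sigma)$ is isomorphic to $\mathcal R_{v,w}$;*
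2. *up to frozen variables, the cluster structure of $\mathcal R_{v,w}$ is that of $\mathcal A_k(\Sigma)$;*
3. *Lusztig's totally positive part $\mathcal R^{>0}_{v,w}$ is a trivial bundle over $\mathcal T_k(\Sigma)$, with fibres homeomorphic to a Euclidean space.*

The precise meaning of (2) is given in Theorem 4.3. It follows, for instance, that the mapping class group of any compact oriented surface with boundary acts faithfully on some stratum of a flag variety (Corollary 5.3).

**1.4.** The next application needs almost no hypothesis on the marked points.

**Theorem 1.2.** *Let $\Sigma$ be a marked surface with at least two marked points, and let $k\ge2$. There is a monoidal Serre subcategory $\mathscr C$ of modules over quiver Hecke algebras of type $A$, and there are real simple objects $P_1,\dots,P_f$ of $\mathscr C$ commuting with all its simple objects, such that*
$$\big(\mathbb C\otimes K_0(\mathscr C)\big)\big[\,[P_1]^{-1},\dots,[P_f]^{-1}\big]$$
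*is a cluster algebra of full rank with exchange quiver $Q_k(\Sigma)$ and frozen variables $[P_i]$. All cluster monomials are classes of real simple objects.*

Here gradings are forgotten. So these cluster algebras inherit Lusztig's dual canonical basis, in every genus and every rank. To our knowledge, categorifications of this kind were previously available only for discs [Q] and in acyclic cases, such as annuli with $k=2$ [KQ].

We do not treat punctured surfaces or groups of other types, and we do not determine the best $m_0$. Some hypothesis is needed in Theorem 1.1: strata are locally acyclic, whereas $Q_2(\Sigma)$ is not when there is a single marked point [Mu].

**1.5.** The proof inflates a stratum, replacing each entry of $v$ and $w$ by a block of size $k$. The parameters of Marsh and Rietsch [MR] then become matrices, which we read as the holonomies of a local system.

Several ingredients have precedents. Our surface is essentially the conjugate surface of [GLSS]. Matrix-valued networks appear in [GK], and inflation is related to Legendrian satellites [LR]. Strata that are tori are studied in [MT]. Reading a seed from the boundary of its torus is the method of [GLSS], and freezing a categorification is a technique of [Q].

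Section 2 shows that a torus determines its seed and recalls the two cluster structures. Section 3 describes inflated strata by matrices. Section 4 proves Theorem 1.1, and Section 5 proves Theorem 1.2. Section 6 contains examples.

## 2. Cluster structures and their tori

In this section we reduce the comparison of two cluster structures to the comparison of two open subsets.

**2.1.** A seed consists of variables $x_i$ and an extended exchange matrix $(b_{ij})$. We assume that its principal part is skew-symmetric and that no column is zero. Frozen variables are inverted. For mutable $j$ put $\hat y_j=\prod_i x_i^{b_{ij}}$. Changing the signs of all columns in a connected component of the exchange quiver does not change the cluster variables, and we do not distinguish quivers related in this way.

Let $Y$ be an irreducible affine variety with factorial coordinate ring. We call a seed of $\mathbb C(Y)$ *regular* if the following two conditions hold.

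- Its frozen variables are units of $\mathbb C[Y]$.
- For its cluster and for each adjacent cluster, the variables lie in $\mathbb C[Y]$, and inverting them gives their Laurent polynomial ring.

We write $T$ and $T_j$ for the resulting open tori of $Y$. If $\mathbb C[Y]$ is a cluster algebra, all its seeds are regular. A regular seed stays regular when we freeze some variables and remove their zero loci.

**Lemma 2.1.** *Consider a regular seed.*

(a) *The mutable $x_j$ are pairwise non-associate primes. Hence the divisors $D_j=\{x_j=0\}$ are the components of $Y\setminus T$.*

(b) *We have $\hat y_j=-1$ on $D_j$. A unit of $\mathbb C[T]$ restricts to a nonzero constant on $D_j$ only if it lies in $\mathbb C^*\hat y_j^{\mathbb Z}$.*

*Proof* — (a) We follow [GLS2]. On $T_i$, the variable $x_i$ is a unit times $1+\hat y_i$, so it is not a unit, while the other variables are units. Thus the mutable variables are non-units and are pairwise non-associate.

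A factor of $x_j$ is a unit on $T$, hence of the form $c\prod x_i^{a_i}$. It is also a unit on $T_i$ for mutable $i\ne j$, so $a_i=0$. It is regular on $T_j$, so $a_j\ge0$. Therefore $x_j$ is irreducible.

(b) The set $D_j\cap T_j$ is the hypersurface $\hat y_j=-1$. It is nonempty, hence dense in $D_j$, and it is a coset of the kernel of the character $\hat y_j$ of $T_j$. If $c\prod x_i^{a_i}$ is a nonzero constant on it, then $a_j=0$, and $\prod x_i^{a_i}$ is a character of $T_j$ trivial on this kernel. □

**2.2.** We can now compare two seeds with the same torus.

**Proposition 2.2.** *Let $Y,Z$ be as in §2.1, with regular seeds $(x_i)$ and $(z_i)$. Let $p:Z\to Y$ be a principal bundle under a diagonalizable group $D$. Assume that $p^{-1}(T_Y)=T_Z$ and that every $z_i$ is an eigenvector of $D$. Then the mutable indices can be matched so that*
$$p^*x_j\in\mathbb C[Z]^\times z_j,\qquad p^*\hat y_j^{\,Y}=(\hat y_j^{\,Z})^{\varepsilon_j},\qquad \varepsilon_j=\pm1,$$
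*with $\varepsilon$ constant on connected components of the quiver. The exchange quivers agree, and these relations persist under all mutations.*

*Proof* — Each divisor $D^Z_j$ is $D$-stable, so it is the preimage of a component of $Y\setminus T_Y$. This matches the indices. Since $p$ is smooth, $p^*x_j$ and $z_j$ have the same divisor, and their ratio is a unit.

The function $\hat y^Z_j$ is an eigenvector of $D$, equal to $-1$ on the stable divisor $D_j^Z$. Hence it is invariant and descends to $T_Y$. By Lemma 2.1(b), applied on $Y$ and on $Z$, each of $p^*\hat y^Y_j$ and $\hat y^Z_j$ is a scalar times a power of the other. So the exponent is $\pm1$. Evaluation on $D^Z_j$ shows that the scalar is $1$.

For mutable $i$, the entry $b_{ij}$ is the order of $\hat y_j$ along $D_i$. Thus $b^Y_{ij}=\varepsilon_jb^Z_{ij}$, and skew-symmetry gives $\varepsilon_i=\varepsilon_j$ whenever $b_{ij}\neq0$.

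Finally, mutation at $j$ is given by
$$x_j'=x_j^{-1}(1+\hat y_j)\prod_i x_i^{[-b_{ij}]_+},\qquad \hat y_j'=\hat y_j^{-1},\qquad \hat y_i'=\hat y_i\,\hat y_j^{[b_{ji}]_+}(1+\hat y_j)^{-b_{ji}}\quad(i\neq j).$$
These formulas are compatible with replacing $(b,\hat y)$ by $(-b,\hat y^{-1})$. So they preserve the stated relations. □

**2.3.** Write $gB\xrightarrow{u}g'B$ if $g^{-1}g'\in BuB$. Let $\mathbf w=(i_1,\dots,i_r)$ be a reduced word for $w$, and put $w_{(c)}=s_{i_1}\cdots s_{i_c}$. For $v\le w$ define
$$v_{(r)}=v,\qquad v_{(c-1)}=\min\big(v_{(c)},\,v_{(c)}s_{i_c}\big).$$
Then $v_{(0)}=e$. The index $c$ is *solid* if $v_{(c-1)}=v_{(c)}$, and *hollow* otherwise. The set $J$ of solid indices has $\ell(w)-\ell(v)$ elements.

Every $F\in C_w$ is the end of a unique chain of flags $F^0=B,F^1,\dots,F^r=F$ with $F^{c-1}\xrightarrow{s_{i_c}}F^c$. The *Deodhar torus* of $\mathbf w$ is the set of $F$ such that $F^c\in C^{v_{(c)}}$ for all $c$ [D, MR].

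**Theorem 2.3** ([GLSS, CGGLSS]). *The ring $\mathbb C[\mathcal R_{v,w}]$ is factorial, and it is a locally acyclic cluster algebra of full rank. Every reduced word gives a seed whose torus is the Deodhar torus.*

By the Chamber Ansatz [MR], the variables of this seed identify $\mathcal R^{>0}_{v,w}$ with $\mathbb R_{>0}^{\ell(w)-\ell(v)}$. By [SSB], the exchange quivers are those of Leclerc's reachable cluster-tilting objects. For $v=e$ they are therefore the exchange quivers of the cluster algebra $\mathbb C[N(w)]$ of [GLS1].

**2.4.**  The space $\mathcal A_k(\Sigma)$ parametrizes twisted $SL_k$-local systems with a decorated flag at each marked point, consecutive flags being transversal. We fix a framing of $\Sigma$ and use it to identify twisted local systems with ordinary ones. This only affects signs.

A *decorated triangulation* is an ideal triangulation with an apex and a reduced word for $w_0\in S_k$ chosen in each triangle. If the flags at the ends of the side opposite the apex are transversal, the word determines a chain of flags joining them.

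**Theorem 2.4** ([FG, GS, IOS]). *Decorated triangulations define mutation equivalent seeds. Their variables are multihomogeneous $SL_k$-invariant functions of the decorated flags at the vertices of a triangle. These variables are all nonzero exactly when:*

(a) *the flags at the two ends of every edge are transversal;*

(b) *in every triangle, all flags of the chain are transversal to the flag at the apex.*

*If $\Sigma$ has at least two marked points, then $\mathbb C[\mathcal A_k(\Sigma)]$ equals both the cluster algebra and the upper cluster algebra.*

The functions $\hat y_j$ are, up to inversion, the Fock–Goncharov coordinates of the underlying framed $PGL_k$-local system. The space $\mathcal T_k(\Sigma)$ is the locus where these coordinates are positive. Every framed $PGL_k$-local system lifts to a decorated one, since $\pi_1(\Sigma)$ is free. Hence the $\hat y_j$ are algebraically independent, that is, the seeds have full rank.

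## 3. A matrix description of inflated strata

In this section we let the parameters of Marsh and Rietsch be invertible matrices.

**3.1.** From now on $n=kN$ and $\mathbb C^n=V_1\oplus\cdots\oplus V_N$, where $V_a=\mathbb C^k$. For $u\in S_N$, let $\bar u\in S_n$ be the permutation sending $V_a$ identically to $V_{u(a)}$. Then $\ell(\bar u)=k^2\ell(u)$. Put
$$\rho_u(p,i)=\#\{j\le i: u(j)\le p\}.$$

Let $L=GL_k^N$. Let $U$ and $U^-$ be the block upper and block lower unitriangular groups, and put $P=LU$. A point of $G/P$ is a flag $\mathcal F=(\mathcal F_i)$ with $\dim\mathcal F_i=ki$. Let $G_i=GL(V_i\oplus V_{i+1})$. For a $k\times k$ matrix $X$ put
$$y_i(X)=\begin{pmatrix}1&0\\X&1\end{pmatrix}\in G_i .$$

Fix $v\le w$ in $S_N$ and a reduced word $\mathbf w$, with the notation of §2.3. Since $\bar v$ and $\bar w$ normalize $L$, the variety
$$\mathcal R^P_{v,w}=(U\bar wP\cap U^-\bar vP)/P$$
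is the intersection of a $B$-orbit and a $B^-$-orbit. It is therefore smooth, of pure dimension $k^2|J|$.

The projection $C_{\bar w}\to U\bar wP/P$ is an isomorphism. So the points $\mathcal F$ of its target correspond bijectively to chains $\mathcal F^0=P,\dots,\mathcal F^r=\mathcal F$ with steps of the following form: writing $i=i_c$,
$$\mathcal F^{c-1}=gP,\qquad \mathcal F^c=ghP,\qquad h\in G_i,\qquad hV_i\cap V_i=0 .$$

**Lemma 3.1.** *Let $u\in S_N$ satisfy $u(i)<u(i+1)$. Let $g\in U^-\bar u$ and $h\in G_i$. Put $\Pi=hV_i$ and $\mathcal F=ghP$.*

(a) *For $u(i)\le p<u(i+1)$ we have*
$$\dim(\mathcal F_i\cap V_{>p})=k\big(i-\rho_u(p,i)\big)+\dim(\Pi\cap V_{i+1}).$$

(b) *We have $\mathcal F\in U^-\bar uP/P$ if and only if $\Pi\cap V_{i+1}=0$. We have $\mathcal F\in U^-\bar u\bar s_iP/P$ if and only if $\Pi=V_{i+1}$.*

*Proof* — The group $U^-$ preserves $V_{>p}=\bigoplus_{a>p}V_a$, so we may take $g=\bar u$. Then $\mathcal F_i=\bar u\Pi\oplus\bigoplus_{j<i}V_{u(j)}$, which gives (a).

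The dimension in (a) is constant on $U^-$-orbits, so the conditions in (b) are necessary. Conversely, if $\Pi\cap V_{i+1}=0$, then $hP=y_i(X)P$ for some $X$, and $\bar uy_i(X)\bar u^{-1}\in U^-$. If $\Pi=V_{i+1}$, then $hP=\bar s_iP$. □

**3.2.** For $\mathbf X=(X_c)\in GL_k^J$ put $g_c=y_{i_c}(X_c)$ if $c$ is solid, and $g_c=\bar s_{i_c}$ if $c$ is hollow. Put $g_{(c)}=g_1\cdots g_c$. We always have $v_{(c-1)}(i_c)<v_{(c-1)}(i_c+1)$, so by induction $g_{(c)}\in U^-\bar v_{(c)}$.

We say that $(v,\mathbf w)$ is *toric* if for every $c\in J$, writing $i=i_c$, there exists $p$ such that
$$v_{(c)}(i)\le p<v_{(c)}(i+1),\qquad \rho_{w_{(c-1)}}(p,i)=\rho_{v_{(c)}}(p,i).\tag{1}$$

**Proposition 3.2.** *The map $\phi:\mathbf X\mapsto g_{(r)}P$ is an open immersion of $GL_k^J$ into $\mathcal R^P_{v,w}$. Its image consists of the flags $\mathcal F$ such that $\mathcal F^c\in U^-\bar v_{(c)}P/P$ for all $c$. If $(v,\mathbf w)$ is toric, then $\phi$ is an isomorphism.*

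*Proof* — Suppose that $\mathcal F^{c-1}=g_{(c-1)}P$, and put $i=i_c$. Lemma 3.1(b) determines the possible next terms that lie in $U^-\bar v_{(c)}P/P$.

- If $c$ is solid, $\Pi$ must be complementary to both $V_i$ and $V_{i+1}$. So the next term is $g_{(c-1)}y_i(X)P$ for a unique invertible $X$.
- If $c$ is hollow, the only possibility is $g_{(c-1)}\bar s_iP$.

Thus $\phi$ is injective and has the stated image. Its source and target are smooth of the same dimension, so it is an open immersion by Zariski's main theorem.

Now assume (1), and let $\mathcal F\in\mathcal R^P_{v,w}$. We show by descending induction that $\mathcal F^c\in U^-\bar v_{(c)}P/P$ for all $c$. Suppose this holds for $c$, and put $u=v_{(c-1)}$.

If $c$ is hollow, write $\mathcal F^c=g\bar s_iP$ with $g\in U^-\bar u$. Then $\mathcal F^{c-1}=ghP$, with $\Pi=hV_i$ complementary to $V_{i+1}$, and Lemma 3.1(b) applies.

If $c$ is solid, write $\mathcal F^c=gP$ with $g\in U^-\bar u$, and $\mathcal F^{c-1}=ghP$. Take $p$ as in (1). Since $\mathcal F^{c-1}\in U\bar w_{(c-1)}P/P$, we have
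$$\dim(\mathcal F^{c-1}_i\cap V_{\le p})=k\rho_{w_{(c-1)}}(p,i)=k\rho_u(p,i).$$
Therefore $\dim(\mathcal F^{c-1}_i\cap V_{>p})\le k(i-\rho_u(p,i))$. Lemma 3.1(a) gives $\Pi\cap V_{i+1}=0$, and Lemma 3.1(b) applies again. □

**3.3.** We now return to complete flags. Let $L'$ be a block diagonal Levi subgroup, and let $z\in S_n$ be increasing on each of its blocks. Then $z(B^-\cap L')z^{-1}\subset B^-$. Hence, for $g\in B^-z$, $\lambda\in L'$ and $u$ in the Weyl group of $L'$,
$$g\lambda B\in C^{zu}\iff\lambda\in(B^-\cap L')\,u\,(B\cap L').\tag{2}$$

Define $\lambda_c=(\lambda_{c,1},\dots,\lambda_{c,N})\in L$ inductively, starting from $\lambda_0=1$. Only the components $i=i_c$ and $i+1$ change at step $c$. They are exchanged if $c$ is hollow. If $c$ is solid, they become
$$\lambda_{c,i}=X_c^{-1}\lambda_{c-1,i+1},\qquad \lambda_{c,i+1}=-X_c\lambda_{c-1,i}.\tag{3}$$

**Proposition 3.3.** *The flags $F^c=g_{(c)}\lambda_cB$ satisfy $F^{c-1}\xrightarrow{\bar s_{i_c}}F^c$. Let $u,u'\in S_k^N$. The part of $\mathcal R_{\bar vu,\bar wu'}$ lying over the image of $\phi$ is isomorphic to the variety of tuples $(\mathbf X,f_1,\dots,f_N)$, where the $f_j$ are flags of $\mathbb C^k$ such that*
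$$\lambda_{r,j}E\xrightarrow{u'_j}f_j,\qquad f_j\in C^{u_j}.$$

*Proof* — For hollow $c$ we have $\lambda_{c-1}^{-1}g_c\lambda_c=\bar s_i$. For solid $c$, put $Y=\lambda_{c-1,i}^{-1}X_c^{-1}\lambda_{c-1,i+1}$. Then $\lambda_{c-1}^{-1}g_c\lambda_c$ is the element
$$\begin{pmatrix}Y&0\\1&-Y^{-1}\end{pmatrix}=\begin{pmatrix}1&Y\\0&1\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}1&-Y^{-1}\\0&1\end{pmatrix}$$
of $G_i$. This proves the first claim, and shows that $F^r\in C_{\bar w}$.

The bundle $G/B\to G/P$ is trivialized over $GL_k^J$ by $(\mathbf X,\lambda)\mapsto g_{(r)}\lambda B$, with $\lambda\in L$ taken modulo $B\cap L$. Let $f_j$ be the flag defined by the $j$th component of $\lambda$. Since $\ell(\bar wu')=\ell(\bar w)+\ell(u')$, the flag $g_{(r)}\lambda B$ lies in $C_{\bar wu'}$ exactly when it is in position $u'$ from $F^r$. This is the first condition. The second one follows from (2). □

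## 4. The surface of a reduced word

In this section we interpret the matrices $X_c$ as holonomies and prove Theorem 1.1.

**4.1.** Assume that $N\ge2$. Assume also that the graph on $\{1,\dots,N\}$ with an edge $\{v_{(c)}(i_c),v_{(c)}(i_c+1)\}$ for each $c\in J$ is connected.

Take $2N$ points $1^\pm,\dots,N^\pm$, and arcs $\gamma_{c,j}$ from $w_{(c)}(j)^+$ to $v_{(c)}(j)^-$. Write $i=i_c$. We identify $\gamma_{c,j}$ with $\gamma_{c-1,j}$ for $j\ne i,i+1$. If $c$ is hollow, we also identify $\gamma_{c,i}$ with $\gamma_{c-1,i+1}$, and $\gamma_{c,i+1}$ with $\gamma_{c-1,i}$.

If $c$ is solid, put
$$\alpha=w_{(c-1)}(i),\quad\alpha'=w_{(c-1)}(i+1),\quad a=v_{(c)}(i),\quad a'=v_{(c)}(i+1).$$
We glue in a quadrilateral $\Diamond_c$ with successive vertices $\alpha^+,a^-,\alpha'^+,a'^-$ and successive sides $\gamma_{c-1,i},\gamma_{c,i},\gamma_{c-1,i+1},\gamma_{c,i+1}$.

An arc lies on at most two quadrilaterals, which traverse it in opposite directions. The corners at each vertex form a single fan. So we obtain a marked surface $\Sigma(v,\mathbf w)$.

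Its boundary consists of the arcs $\gamma_{0,j}$, which we pin, and the arcs $\gamma_{r,j}$. Its boundary components therefore correspond to the cycles of $wv^{-1}$, a cycle of length $d$ giving $2d$ marked points. There are $N+2|J|$ arcs, so the Euler characteristic is $N-|J|$.

To allow odd numbers of marked points, let $S\subset\{1,\dots,N\}$ be such that $v(S)$ meets each cycle at most once. Glue a triangle to $\gamma_{r,j}$ for each $j\in S$, and call the result $\Sigma$. Let $u_S\in S_k^N$ have components $w_0$ for $j\in S$ and $e$ for $j\notin S$. Put $\tilde w=\bar wu_S$.

**Theorem 4.1.** *The space $M_k(\Sigma)$ is isomorphic to the open subset of $\mathcal R_{\bar v,\tilde w}$ lying over the image of $\phi$. If $(v,\mathbf w)$ is toric, then $M_k(\Sigma)\cong\mathcal R_{\bar v,\tilde w}$.*

*Proof* — Let $d_c$ be the diagonal of $\Diamond_c$ from $a^-$ to $a'^-$. Cutting $\Sigma(v,\mathbf w)$ along all the $d_c$ leaves one fan of triangles around each point $\alpha^+$. Each fan collapses onto its chain of diagonals. Hence the $d_c$ form a spine of $\Sigma$, with vertices $1^-,\dots,N^-$.

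A local system with bases on the pinned arcs is thus the same as a family $\mathbf X\in GL_k^J$ of transports along the $d_c$. By (3), the transport along $\gamma_{c,j}$ is $\pm\lambda_{c,j}$. So, in the basis at $v_{(c)}(j)^-$, the flags at the two ends of this arc are $\lambda_{c,j}E$ and $E^-$.

For $j\notin S$, the definition of $M_k(\Sigma)$ requires $\lambda_{r,j}E$ to be transversal to $E^-$. For $j\in S$, it requires an additional flag $f_j$ transversal to both. This is the variety of Proposition 3.3 with $u=e$ and $u'=u_S$. The last claim follows from Proposition 3.2. □

In particular, $M_k(\Sigma)$ is a principal open subset of the product of $GL_k^J$ with an affine space. It is therefore affine and factorial. Other choices of $u,u'$ in Proposition 3.3 give moduli spaces with other relative positions prescribed along the boundary.

**4.2.** Triangulate $\Sigma$ by drawing in each $\Diamond_c$ the diagonal from $\alpha^+$ to $\alpha'^+$. Decorate the triangle with apex $a^-$ and the triangle with apex $a'^-$ by the words
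$$(s_{k-1}\cdots s_1)(s_{k-1}\cdots s_2)\cdots(s_{k-1}),\qquad (s_1\cdots s_{k-1})(s_1\cdots s_{k-2})\cdots(s_1)$$
respectively. For two transversal flags $A$ and $C$, the subspaces occurring in the first chain are the $A_p+C_q$ with $p+q\le k$. Those occurring in the second are the $A_p\cap C_q$ with $p+q\ge k$. One checks this in a basis adapted to both flags. For $j\in S$, give the extra triangle the apex $v(j)^-$ and any reduced word.

We form a reduced word for $\tilde w$ as follows. Replace each letter $s_i$ of $\mathbf w$ by a reduced word for $\bar s_i$. Then append, in each block $j\in S$, the word chosen for its triangle.

**Proposition 4.2.** *The Deodhar torus of this word is the subset of $M_k(\Sigma)$ defined by conditions (a) and (b) of Theorem 2.4.*

*Proof* — We first apply the recursion of §2.3 to $\bar v$. The appended letters are solid, because $\bar v$ is increasing on each block. If $c$ is hollow, all letters of $\bar s_{i_c}$ are hollow, because $\bar v_{(c)}=\bar v_{(c-1)}\bar s_{i_c}$ and lengths add. If $c$ is solid, they are all solid, because $\bar v_{(c)}$ is increasing on the union of blocks $i_c$ and $i_c+1$.

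By Proposition 3.2, the Deodhar torus therefore lies in $M_k(\Sigma)$. Now take a point of $M_k(\Sigma)$. By Proposition 3.3, its chain contains the flags $F^c$. By (2), the conditions $F^c\in C^{\bar v_{(c)}}$ say that the flags at the ends of every $\gamma_{c,j}$ are transversal. Assume this. It remains to examine the other flags of the chain.

*Hollow steps.* If $F'\xrightarrow{s}F$ and $F\in C^z$ with $zs<z$, then $F'\in C^{zs}$. So these steps impose no further condition.

*Appended letters.* By (2), they impose condition (b) in the extra triangles.

*Solid steps.* The flags between $F^{c-1}$ and $F^c$ are determined by flags of $V_i\oplus V_{i+1}$. By (2), the condition on each of them is transversality to the opposite flag $\mathcal E$ of this space.

Identify $V_{i+1}$ with $V=V_i$ by means of $X_c$. Let $A,A',D,D'$ be the flags at $\alpha^+,\alpha'^+,a^-,a'^-$, transported to $V$ inside $\Diamond_c$. By (3), the first $k$ subspaces of the initial and final flags are
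$$A_p\oplus0\qquad\text{and}\qquad\{(z,z):z\in A'_q\}.$$
Also $\mathcal E_s=0\oplus D'_s$ and $\mathcal E_{k+s}=D_s\oplus V$ for $0\le s\le k$.

A reduced word for $\bar s_i$ passes through shuffles of the two blocks. These are lattice paths which sweep out a $k\times k$ square one box at a time. So the subspaces occurring in the chain are exactly
$$\Phi_{p,q}=\{(z+z',z'): z\in A_p,\ z'\in A'_q\},\qquad 0\le p,q\le k .$$
The condition $\Phi_{p,q}\cap\mathcal E_{2k-p-q}=0$ reads
$$A_p\oplus A'_q\oplus D_{k-p-q}=V\quad(p+q\le k),\qquad A_p\cap A'_q\cap D'_{2k-p-q}=0\quad(p+q\ge k).$$
For $p+q=k$ these say that $A$ and $A'$ are transversal, which is (a) for the diagonal. The remaining conditions are (b) for the two triangles. □

**4.3.** Let $H$ be the diagonal torus of $SL_k$. Let $M^1\subset M_k(\Sigma)$ be defined by $\det X_c=1$ for all $c$.

A decorated flag at $a^+$ and a transversal flag at $a^-$ determine a unimodular basis on the pinned arc. The decorations at the other marked points are then arbitrary, and these bases trivialize them. Hence $\mathcal A_k(\Sigma)\cong M^1\times H^{N+|S|}$. Multiplying each $X_c$ by a scalar $t_c$ gives a map
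$$p:Z=\mathcal A_k(\Sigma)\times(\mathbb C^*)^J\longrightarrow M_k(\Sigma).$$
It is a principal bundle under $D=H^{N+|S|}\times\mu_k^J$. The variety $Z$ is affine and factorial. We regard the $t_c$ as additional frozen variables.

**Theorem 4.3.** *There is a set $K$ of mutable variables of the Deodhar seed of $\mathcal R_{\bar v,\tilde w}$ such that $M_k(\Sigma)$ is their nonvanishing locus. The set $K$ is empty if $(v,\mathbf w)$ is toric.*

*After freezing $K$, the exchange quiver is $Q_k(\Sigma)$. The map $p^*$ gives bijections between cluster variables and between clusters, up to units. It sends each $\hat y_j$ to the corresponding Fock–Goncharov coordinate or to its inverse.*

*Proof* — The open subset $M_k(\Sigma)$ is affine, so its complement is a union of divisors. It contains the Deodhar torus. By Theorem 2.3 and Lemma 2.1(a), these divisors are the zero loci of some mutable variables. This defines $K$, and freezing $K$ gives a regular seed on $M_k(\Sigma)$.

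By Theorem 2.4, the decorated triangulation of §4.2 gives a regular seed on $Z$. Its variables are eigenvectors of $D$. Indeed, on each triangle the action of $D$ amounts to a change of decorations. By Proposition 4.2, $p^{-1}$ of the Deodhar torus is the torus of this seed. Now apply Proposition 2.2. □

**4.4.** It remains to find enough toric pairs.

**Proposition 4.4.** *Given $g\ge0$ and $b\ge1$, there is an integer $d_0$ with the following property. For all $d_1,\dots,d_b\ge d_0$ there is a toric pair $(v,\mathbf w)$ such that $\Sigma(v,\mathbf w)$ has genus $g$ and $b$ boundary components, carrying $2d_1,\dots,2d_b$ marked points.*

*Proof* — Choose a ribbon graph $\Gamma$ of genus $g$ with $b$ boundary components. We may assume that all valences are at most $3$ and that each boundary component passes through a leaf. After subdividing, we may also assume that $\Gamma$ is simple and bipartite.

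Let $\sigma_\bullet$ and $\sigma_\circ$ be the permutations of the edges given by rotation around the black and the white vertices. The boundary components correspond to the cycles of $\sigma_\bullet\sigma_\circ$. Prolonging a leaf by one edge increases the length of the corresponding cycle by one. So these lengths can be any sufficiently large integers $d_i$.

Order the black vertices and the white vertices. Number the edges $1,\dots,N$ lexicographically by (black end, white end). Let $v(j)$ be the edge which comes $j$th in the lexicographic order by (white end, black end). The values of $v$ are thus divided into black intervals, and its positions into white intervals. The permutation $v^{-1}$ is increasing on each black interval. Since $\Gamma$ is simple, $v$ sends the elements of a white interval to distinct black intervals, in increasing order.

Put
$$x=\sigma_\bullet,\qquad y=v^{-1}\sigma_\circ v,\qquad w=xvy .$$
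Then $x$ acts as a cycle on each black interval, and $y$ acts as a cycle on each white interval. These intervals have size at most $3$. So each of $x$ and $y$ is a product of distinct simple reflections.

We have $\ell(xv)=\ell(x)+\ell(v)$, and $xv$ is increasing on white intervals. Hence concatenating reduced words for $x$, $v$ and $y$ gives a reduced word $\mathbf w$. Its solid letters are those of $x$ and of $y$.

We check (1).

- For a letter $s_i$ of $x$, we have $v_{(c)}=e$, and $w_{(c-1)}$ does not involve $s_i$. So $p=i$ works.
- For a letter $s_i$ of $y$, we have $v_{(c)}=v$ and $w_{(c-1)}=xvy'$, where $y'$ does not involve $s_i$. Let $p$ be the last element of the black interval containing $v(i)$. Then $v(i)\le p<v(i+1)$. Since $x$ preserves $[1,p]$ and $y'$ preserves $[1,i]$, we have $\rho_{xvy'}(p,i)=\rho_v(p,i)$.

The graph of §4.1 connects any two edges of $\Gamma$ that have a common end, so it is connected. We have $wv^{-1}=\sigma_\bullet\sigma_\circ$, which gives the required boundary. Finally $|J|=2N-\#\{\text{vertices of }\Gamma\}$, so $N-|J|=\chi(\Gamma)$. The genus is therefore $g$. □

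**4.5.** *Proof of Theorem 1.1* — Take $m_0=2d_0$. Apply Proposition 4.4 with $d_i=\lfloor m_i/2\rfloor$, and let $S$ select the components for which $m_i$ is odd. The required permutations are $\bar v$ and $\tilde w$.

Part (1) is Theorem 4.1, and part (2) is Theorem 4.3. For (3), use logarithms of cluster variables as coordinates on the totally positive part. By Theorem 4.3, the map to framed $PGL_k$-local systems is given by the linear forms $\pm\log\hat y_j$. These are independent because the seed has full rank. □

## 5. Categorification

In this section we transfer the representation theory of strata to surfaces.

**5.1.** We first remove the hypothesis on the marked points.

**Proposition 5.1.** *For every marked surface $\Sigma$ and every $k\ge2$, the quiver $Q_k(\Sigma)$ is a full subquiver of an exchange quiver of $\mathbb C[N(z)]$, for some permutation $z$.*

*Proof* — Write $\Sigma'\preceq\Sigma''$ if $Q_k(\Sigma')$ is a full subquiver of a quiver mutation equivalent to $Q_k(\Sigma'')$. This relation is transitive. The quivers are assembled triangle by triangle, so the relation holds when $\Sigma'$ is obtained by cutting $\Sigma''$ along arcs. It also holds when $\Sigma''$ is obtained from $\Sigma'$ by adding marked points, since this amounts to gluing on triangles.

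By Proposition 4.4, we have $\Sigma\preceq\Sigma(v,\mathbf w)$ for some pair $(v,\mathbf w)$. Now consider $\Sigma(e,\mathbf w)$, in which every letter contributes a quadrilateral. Cut it along $d_c$ for each $c$ that is hollow for $v$.

The two halves of such a quadrilateral are triangles. One joins $\gamma_{c-1,i}$ to $\gamma_{c,i+1}$, and the other joins $\gamma_{c-1,i+1}$ to $\gamma_{c,i}$. These are exactly the pairs of arcs identified in $\Sigma(v,\mathbf w)$. So the cut surface is obtained from $\Sigma(v,\mathbf w)$ by inserting triangles along arcs, which only adds marked points. In particular $\Sigma(e,\mathbf w)$ is connected, and $\Sigma\preceq\Sigma(e,\mathbf w)$.

By Theorem 4.3, $Q_k(\Sigma(e,\mathbf w))$ is a full subquiver of an exchange quiver of $\mathcal R_{e,\bar w}$. We conclude by §2.3. □

**5.2.** We also need a standard change of coefficients.

**Lemma 5.2.** *Consider two seeds of full rank with the same exchange quiver. If the cluster algebra equals the upper cluster algebra for one of them, the same is true for the other.*

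*Proof* — Both extended matrices can be enlarged to a common one by appending frozen rows. So it suffices to compare a matrix of full rank with the matrix obtained by appending one row, with frozen variable $t$.

Write the new row as $\sum_i a_i\,(\text{row }i)$, with $a_i\in\frac1d\mathbb Z$. The substitution $x_i\mapsto x_it^{a_i}$ matches the $\hat y_j$ of the two seeds. It therefore matches all cluster variables, up to powers of $t^{1/d}$. After adjoining $t^{\pm1/d}$, it identifies the two cluster algebras and also the two upper cluster algebras. These extensions of scalars are faithfully flat. □

**5.3.** We use the following results of Kang, Kashiwara, Kim and Oh [KKKO], over a field of characteristic zero.

- The ring $\mathbb C[N(z)]$ is the complexified Grothendieck ring of a monoidal category $\mathscr C_z$ of modules over quiver Hecke algebras. Its cluster monomials are classes of real simple objects.
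- Let $P$ be real simple, and let $M,M'$ be simple. If $P\circ M$ and $P\circ M'$ are simple, then $P\circ M''$ is simple for every simple subquotient $M''$ of $M\circ M'$ [KKKO, §3.2].

*Proof of Theorem 1.2* — Take a seed of $\mathbb C[N(z)]$ as in Proposition 5.1. Freeze all variables outside $Q_k(\Sigma)$, and let $P_1,\dots,P_f$ be the simple objects corresponding to the frozen variables. The resulting seed has full rank. Let $A$ and $A^{\rm up}$ be its cluster algebra and its upper cluster algebra. By Theorem 2.4 and Lemma 5.2, $A=A^{\rm up}$.

Let $\mathscr C\subset\mathscr C_z$ be the Serre subcategory generated by the simple objects $M$ such that every $P_i\circ M$ is simple. It is monoidal, by the second result above.

Every cluster of $A$ is a cluster of $\mathbb C[N(z)]$ containing all the $[P_i]$. So all its monomials are classes of real simple objects of $\mathscr C$. This shows that the localized Grothendieck ring of $\mathscr C$ contains $A$. It is contained in $A^{\rm up}$, by the Laurent phenomenon for $\mathbb C[N(z)]$. Hence it equals $A$. □

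Multiplication by $[P_i]$ sends simple classes to simple classes. So the simple classes, divided by monomials in the $[P_i]$, form a basis of $A$. This basis has nonnegative integer structure constants and contains all cluster monomials.

**5.4.** We record some further consequences of Theorem 1.1.

**Corollary 5.3.** *Let $\Sigma$, $k$ and $v\le w$ be as in Theorem 1.1.*

(a) *The quiver $Q_k(\Sigma)$ is locally acyclic, and it is the exchange quiver of a cluster-tilting object in Leclerc's category for $\mathcal R_{v,w}$.*

(b) *The number of points of $M_k(\Sigma)$ over $\mathbb F_q$ is the Kazhdan–Lusztig $R$-polynomial $R_{v,w}(q)$.*

(c) *The mapping class group of $\Sigma$, fixing the boundary pointwise, acts faithfully on $\mathcal R_{v,w}$. It permutes the clusters up to units.*

*Proof* — Part (a) follows from §2.3 and Theorem 4.3. For (b), the bijections of Section 3 are valid over any field, and $|\mathcal R_{v,w}(\mathbb F_q)|=R_{v,w}(q)$ by [D].

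For (c), the mapping class group acts on $M_k(\Sigma)$ by its definition. It acts faithfully on the fundamental groupoid based at the points $a^-$. This groupoid is free, so its elements are separated by representations in $GL_k$. Since $M_k(\Sigma)$ maps onto a dense subset of these representations, the action on $M_k(\Sigma)$ is faithful.

A mapping class sends the torus of one decorated triangulation to the torus of another. Both are cluster tori of $\mathcal R_{v,w}$, by Theorem 4.3. Now apply Proposition 2.2 with trivial $D$. □

## 6. Examples

**6.1.** Take $N=2$, $v=e$ and $w=s_1$. The surface is a quadrilateral. For $k=2$ we obtain
$$\mathcal R_{1234,\,3412}\cong\{X\in GL_2: x_{11}x_{22}\ne0\}.$$
This variety has $(q-1)^2(q^2-q+1)$ points over $\mathbb F_q$, which is indeed $R_{e,3412}(q)$. The mutable variable is $x_{21}$, and $\hat y^{\pm1}=-x_{11}x_{22}/\det X$.

**6.2.** Let $\Gamma$ be a cycle of length four. Then $v=s_2$ and $w=s_1s_3s_2s_1s_3$. Leclerc uses this pair to exhibit a category $\mathcal C_{v,w}$ of type $A_3$ with four indecomposable projective-injective objects.

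Here $wv^{-1}=(14)(23)$, so the surface is an annulus with four marked points on each boundary component. By (3), the inflated stratum consists of the tuples $(a,b,c,d)\in GL_k^4$ such that
$$c^{-1}b^{-1},\qquad ca^{-1},\qquad d^{-1}b,\qquad da$$
have nonzero leading principal minors. For $k=2$ this is $\mathcal R_{12563478,\,78345612}$. It has dimension $16$ and cluster type $\widetilde A_{4,4}$.

**6.3.** Let $\Gamma=K_{2,3}$, with $\sigma_\bullet=(123)(456)$ and $\sigma_\circ=(14)(25)(36)$. Then
$$v=142536,\qquad w=526341 .$$
The permutation $wv^{-1}$ is a $6$-cycle, and $N-|J|=-1$. So the surface is a torus with one boundary component and twelve marked points.

For every $k\ge2$, its moduli space is a stratum of dimension $7k^2$ in the flag variety of $GL_{6k}$. For $k=2$, a cluster has $15$ mutable variables, one for each arc of a triangulation, and $13$ frozen variables. By the proof of Corollary 5.3(c), the braid group on three strands acts faithfully on each of these strata.

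## Main notation

- §1.1: $G$, $B$, $B^-$, $C_w$, $C^v$, $\mathcal R_{v,w}$.
- §1.2–1.3: $\mathcal A_k(\Sigma)$, $Q_k(\Sigma)$, $\mathcal T_k(\Sigma)$, $M_k(\Sigma)$, $E$, $E^-$.
- §2.1–2.3: $\hat y_j$, $T$, $T_j$, $D_j$, $w_{(c)}$, $v_{(c)}$, $J$.
- §3: $\bar u$, $\rho_u$, $P$, $G_i$, $y_i(X)$, $g_{(c)}$, $\phi$, $\lambda_{c,j}$.
- §4: $\gamma_{c,j}$, $\Diamond_c$, $d_c$, $\Sigma(v,\mathbf w)$, $S$, $\tilde w$, $p$.
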